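# All stationary gap distributions of infinite systems of competing Brownian particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all stationary gap distributions of two-sided and one-sided infinite systems of Brownian particles with unit diffusion coefficients and arbitrary bounded rank-dependent drifts. No moment or independence assumption is made. In the two-sided case we find a conserved quantity, which produces new stationary distributions that are not mixtures of the known product measures. This disproves a conjecture of Sarantsev, and we determine exactly when its conclusion holds. In the one-sided case we prove the Sarantsev–Tsai conjecture, which includes the infinite Atlas model.

## 1. Results

Let $\mathbb K=\mathbb Z$ (the two-sided case) or $\mathbb K=\mathbb N=\{1,2,\dots\}$ (the one-sided case). Fix drifts $(g_k)_{k\in\mathbb K}$ with $\gamma=\sup|g_k|<\infty$. If $\mathbb K=\mathbb N$, put $g_k=0$ for $k\le0$.

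In a system of competing Brownian particles [S1, Definition 1], the particle $X_i$ satisfies $dX_i=g_k\,dt+dW_i$ while it has rank $k$. Write $Y_k$ for the ranked particles and $Z_k=Y_{k+1}-Y_k$ for the gaps. The usual state space $\mathcal V$ consists of the gap sequences of configurations $y$ such that $\sum_ke^{-\alpha y_k^2}<\infty$ for all $\alpha>0$. A *stationary gap distribution* is a probability measure $\mu$ on $\mathcal V$ such that some version of the system has $Z(t)\sim\mu$ for all $t\ge0$.

Define $G_0=0$ and $G_k-G_{k-1}=g_k$. Put
$$\lambda_k^{a,v}=a+2(G_k-vk),\qquad \Sigma=\{(a,v):\lambda_k^{a,v}>0\text{ for all }k\in\mathbb Z\},$$
and let $\pi_{a,v}=\bigotimes_{k\in\mathbb Z}\operatorname{Exp}(\lambda_k^{a,v})$ for $(a,v)\in\Sigma$. These are the measures $\pi_{a,b}$ of [S1], with $b=-2v$ and a shift of $a$.

### Previous results

Sarantsev [S1, Theorem 3.1] proved that the $\pi_{a,v}$ are stationary if $g$ has constant tails or $\sum(g_k-g_\infty)^2<\infty$. He conjectured that their mixtures exhaust the stationary gap distributions [S1, Conjecture 3.2].

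In the one-sided case, Pal and Pitman [PP] found one product stationary measure for the Atlas model. Sarantsev and Tsai [ST] found a one-parameter family and made the analogous conjecture for a class of square-summable drifts.

The strongest result towards that conjecture that I know is due to Banerjee and Budhiraja [BB]. For square-summable drifts, they proved that these one-sided product measures are extremal. Under further drift and integrability assumptions, they showed that there are no other stationary *product* measures. They state the full classification as an open problem. For the driftless one-sided system, a classification under density restrictions is due to Ruzmaikina and Aizenman [RA]. Recent well-posedness and stationarity results, allowing asymmetric collisions, are in [BBR1, BBR2].

### New results

Suppose $(a,v)\in\Sigma$. Call $v$ **rigid** if $\sum_{k\in\mathbb Z}(\lambda_k^{a,v})^{-2}<\infty$, and **soft** otherwise. This does not depend on $a$, since convergence forces $\lambda^{a,v}_k\to\infty$ as $|k|\to\infty$.

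For rigid $v$, choose $a(v)$ so that $\min_k\lambda_k^{a(v),v}=1$. Define the *renormalized length* and the conditioned measures by
$$\ell_v(z)=\lim_{n\to\infty}\sum_{|k|\le n}\Big(z_k-\frac1{\lambda_k^{a(v),v}}\Big),\qquad \nu_{v,s}=\lim_{\varepsilon\downarrow0}\pi_{a(v),v}\big(\,\cdot\mid|\ell_v-s|<\varepsilon\big).$$
Lemma 5 shows that the weak limit exists for every $s\in\mathbb R$ and gives a formula for it.

**Theorem 1.** Let $\mathbb K=\mathbb Z$ and let $g$ be bounded. The stationary gap distributions are exactly the mixtures of the measures in
$$\mathcal E=\{\pi_{a,v}:(a,v)\in\Sigma,\ v\text{ soft}\}\ \cup\ \{\nu_{v,s}:v\text{ rigid},\ s\in\mathbb R\}.$$
The mixing measure is unique, so $\mathcal E$ is the set of extremal stationary gap distributions. In particular, a stationary gap distribution exists if and only if $\Sigma\neq\varnothing$.

**Theorem 2.** Let $\mathbb K=\mathbb N$ and let $g$ be bounded. The stationary gap distributions are exactly the mixtures of the measures $\bigotimes_{k\ge1}\operatorname{Exp}(2G_k-2vk)$, where $v$ satisfies $G_k>vk$ for all $k\geq1$. The mixing measure is unique.

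For example, the stationary gap distributions of the infinite Atlas model are exactly the mixtures of $\bigotimes_{k\ge1}\operatorname{Exp}(2+kb)$, $b\ge0$.

**Corollary 3.** Every two-sided stationary gap distribution is a mixture of the $\pi_{a,v}$ if and only if there is no rigid $v$. This is the case if $\sum(g_k-g_\infty)^2<\infty$. If $g$ has constant tails $g_\pm$ at $\pm\infty$, it is the case if and only if $g_+\le g_-$.

Thus Sarantsev's conjecture fails for $g_k=\mathbf 1_{\{k\ge1\}}$, which is Example 3 of [S1].

### Method

We drive an unknown stationary system and a known one by the same noise and study their discrepancies. This follows Liggett's approach to exclusion processes [L, BLM], and the $\nu_{v,s}$ are analogous to his conditioned blocking measures. Synchronous couplings of rank-based systems are also used in [S2, BB].

The difficulty is that the particle density may grow exponentially, so discrepancies can arrive from infinity at a positive rate. A pressure inequality (Lemma 9) forces negative discrepancies to travel faster than positive ones. However, they cannot overtake them (Lemma 10). Together these facts control the inflow (Proposition 11).

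## 2. Preliminaries

Write $\Delta f_k=f_{k+1}-2f_k+f_{k-1}$. For bounded drifts and initial gaps in $\mathcal V$, the ranked particles satisfy
$$dY_k=g_k\,dt+dB_k+\tfrac12(dL_{k-1}-dL_k);\tag{1}$$
see [S1, Lemma 2.4] and [S2, Lemma 3.5]. Here the $B_k$ are independent Brownian motions. Each $L_k$ is continuous and nondecreasing, and $dL_k$ is carried by $\{Z_k=0\}$. If $\mathbb K=\mathbb N$, then $L_0=0$. Hence
$$dZ_k=(g_{k+1}-g_k)\,dt+dB_{k+1}-dB_k-\tfrac12\Delta\, dL_k.\tag{2}$$
Call an ordered solution of (1) *tempered* if $\sup_{0\le t\le T}\sum_ke^{-\alpha Y_k(t)^2}<\infty$ a.s. for all $\alpha,T>0$.

**Proposition 4.** For every initial gap law on $\mathcal V$, a system of competing Brownian particles exists. Every such system is tempered. Tempered solutions of (1) are pathwise unique, and hence unique in law.

*Proof. Existence.* Let $y$ be the ordered initial configuration. Take the finite systems $X^n$ with names and ranks in $\mathbb K\cap[-n,n]$. Each $X_i^n-y_i$ is a Brownian motion plus a $\gamma$-Lipschitz process. Along a subsequence these processes converge in law, jointly with $y$ and the driving noises, to a family $X_i$ of the same form.

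Given $y$, Gaussian tails bound the probability that particle $i$ visits $[-R,R]$ before time $T$ by a sequence that is summable in $i$ and independent of $n$. So, outside an event of uniformly small probability, the rank of a given particle is determined by finitely many particles. By Girsanov's theorem the limit a.s. has no ties at a fixed $t>0$. Thus the ranks converge at each fixed $t>0$, and the equations pass to the limit. Local finiteness gives continuous ranked paths.

For any version, $E[\sup_{t\le T}e^{-\alpha X_i(t)^2}\mid y]\le Ce^{-\alpha'y_i^2}$ for some $\alpha'>0$. This gives temperedness.

*Uniqueness.* We use a weighted $L^1$ contraction of Kruzhkov type. Let $Y,Y'$ be tempered solutions with the same initial data and noise. On $[0,T]$, the function
$$\phi(t,x)=\exp\Big(-\frac{x^2}{3(T+1-t)}-\gamma^2t\Big)$$
satisfies $\phi_t+\frac12\phi_{xx}+\gamma|\phi_x|\le0$. Cut it off smoothly between $|x|=R$ and $|x|=R+1$. The resulting $\phi^R\geq 0$ satisfies the same inequality with right side $Ce^{-cR^2}$. Set
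$$N_R(t)=\sum_k\Big|\int_{Y_k'(t)}^{Y_k(t)}\phi^R(t,x)\,dx\Big|.$$
For every $\alpha>0$, a.s. only $O(e^{\alpha R^2})$ indices contribute on $[0,T]$.

Let $\sigma_k=\operatorname{sgn}(Y_k-Y_k')$. Since $Y_k-Y_k'$ is continuous with finite variation, smoothing the sign function shows that the differential of the $k$th term is $\sigma_k$ times the differential of the integral.

The coefficient of $dL_k$ in $dN_R$ is $\frac12\phi^R(t,Y_k)(\sigma_{k+1}-\sigma_k)$, which is nonpositive when $Z_k=0$. The terms in $dL_k'$ are nonpositive by symmetry. By Itô's formula, $N_R$ is therefore at most a local martingale plus a continuous adapted increasing process whose value at $T$ tends to $0$ a.s. as $R\to\infty$. Stopping when the latter reaches $\varepsilon$ shows that $N_R(t)\to0$ in probability. Hence $Y=Y'$.

Equation (1) determines the differences $L_k-L_{k-1}$, and at each time some gap is positive. So $L=L'$ as well. Uniqueness in law follows from the Yamada–Watanabe theorem in the form given in [K]. ∎

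### Stationary solutions

Let $I$ be an integer interval. Its *endpoints* are the integers outside $I$ that are adjacent to it. A *stationary solution on $I$* is a solution $(Z,L,B)$ of (2) for $k\in I$ and $t\in\mathbb R$, with $L(0)=B(0)=0$, such that:

- for $k\in I$, $Z_k\ge0$ and $L_k$ has the properties stated after (1);
- at each endpoint $e$, $L_e(t)=\lambda_et$ for a constant $\lambda_e$;
- the joint law of $Z$ and the increments of $L,B$ is invariant under time shifts;
- the increments of $B$ after time $t$ are independent of the past $\mathcal F_t$, which is generated by $Z$ and the increments of $L,B$ up to time $t$.

We always include $B_k$ for all $k\in\mathbb Z$, and we define the increments of $Y$ by (1). For a solution "on $\mathbb K$" with $\mathbb K=\mathbb N$, we require $L_0=0$.

By Proposition 4, every stationary gap distribution is the marginal of a stationary solution on $\mathbb K$. We will classify the marginals of all such solutions, tempered or not.

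For a process $C$ with stationary increments and $C(0)=0$, call $r(C)=EC(1)$ its *rate*. Write $|C|$ for its variation process. We use four facts.

**(F1)** Almost every ergodic component of a stationary solution is a stationary solution. Indeed, up to null sets, invariant events belong to every $\mathcal F_t$.

**(F2)** Stationary solutions can be *joined* by making them conditionally independent given the same $B$. The conditional law of each past depends only on the past increments of $B$, so future increments of $B$ are independent of the joint past. The joint system is stationary, and (F1) applies to it. An ergodic factor is independent of every invariant event of the joint system. It therefore keeps its law in almost every ergodic component.

**(F3)** If real random variables $U,U'$ have the same law and $E(U'-U)^+<\infty$, then $U'-U$ is integrable with mean zero. To see this, truncate both at $\pm M$ and apply monotone convergence to the positive and negative parts of the difference.

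**(F4)** For a stationary solution on $\mathbb K$, in any joining, $P(L_k(1)>0\mid\mathcal F_0)>0$ a.s. for $k\in\mathbb K$. Indeed, $L_k(1)=0$ implies $Z_k(0)+2\gamma+B_{k+1}(1)-B_k(1)\ge0$. Also, $Z_k$ is not identically zero, since its quadratic variation is $2t$.

## 3. Construction of the stationary measures

**Lemma 5.** For rigid $v$ and every $s\in\mathbb R$, the measure $\nu_{v,s}$ exists, and $\ell_v=s$ holds $\nu_{v,s}$-a.s. On each half-line, its marginal is absolutely continuous with respect to that of $\pi_{a(v),v}$.

*Proof.* Write $\pi=\pi_{a(v),v}$, $\lambda=\lambda^{a(v),v}$ and $\ell_J=\sum_{k\in J}(z_k-1/\lambda_k)$. These series converge $\pi$-a.s. and in $L^2$.

If $J$ contains a half-line, then $\ell_J$ has a bounded, continuous, strictly positive density $h_J$. To see this, split off two exponential summands. Their sum has a bounded continuous density that is positive on a right half-line. The remainder is unbounded below, because $\lambda_k=O(|k|+1)$ gives $\sum_J1/\lambda_k=\infty$.

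Now let $J$ be finite or a half-line. The $J$-marginal of $\pi(\,\cdot\mid|\ell_v-s|<\varepsilon)$ converges in total variation to the measure with density
$$h_{J^c}(s-\ell_J)/h_{\mathbb Z}(s)$$
relative to the $J$-marginal of $\pi$. This proves existence and absolute continuity.

For $J=[-n,n]$, the density of $\ell_J$ under $\pi$ is at most $\lambda_0$. Hence, as $n\to\infty$,
$$\nu_{v,s}(|\ell_J-s|>\delta)\le\lambda_0\,\pi(|\ell_{J^c}|>\delta)/h_{\mathbb Z}(s)\to0.\qquad∎$$

Our solutions will have the following forward–backward decomposition, of Lyons–Zheng type [LZ].

**(R)** For $t\geq0$, $Y_k(t)-Y_k(0)-vt=\frac12(B_k(t)+B_k^*(t))$. Here the $B_k^*$ are mutually independent standard Brownian motions, and $B^*|_{[0,T]}$ is independent of $Z(T)$ for every $T$.

In particular, (R) implies $Y_k(t)/t\to v$ a.s.

**Lemma 6.** Suppose $\lambda=\lambda^{a,v}$ is positive on an interval $I$. There is a stationary solution on $I$ with $L_e(t)=\lambda_et$ at the endpoints, marginal $\bigotimes_{k\in I}\operatorname{Exp}(\lambda_k)$, finite rates $r(L_k)$, and property (R).

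*Proof. Finite $I$.* Let $I=\{M+1,\dots,N-1\}$. We use [PP, Theorem 8]: if the proper partial sums $\alpha_k$ of the centered drifts of a finite system are positive, then its gap process is stationary and reversible under $\bigotimes\operatorname{Exp}(2\alpha_k)$.

Apply this to particles $M+1,\dots,N$, adding $\lambda_M/2$ to the lowest drift and $-\lambda_N/2$ to the highest. The mean drift is then $v$, and $2\alpha_k=\lambda_k$.

The center of mass of $\tilde Y(t)=Y(t)-vt$ has Brownian increments that are independent of the gap process. So time reversal on $[0,T]$ preserves the joint law of the gaps and the increments of $\tilde Y$.

Write $\tilde Y_k-\tilde Y_k(0)=B_k+C_k$. The collision local times are occupation densities of the gaps, so reversal turns $C_k(t)$ into $C_k(T)-C_k(T-t)$. The reversed path is therefore driven by $B_k^*(T-t)-B_k^*(T)$, where $B_k^*=B_k+2C_k$. These are independent Brownian motions, independent of the reversed initial state $Z(T)$. This proves (R). Taking expectations in (1) gives $r(L_k)=\lambda_k$.

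*Infinite $I$.* Exhaust $I$ by finite intervals. By (R), the paths $Y_k-Y_k(0)$ are tight, uniformly in $k$. Hence each $Z_k$ and each $L_k-L_{k-1}$ is tight.

The limiting marginal satisfies $\sum_Iz_k=\infty$ a.s. So, given $T$, there is a finite interval $J\subset I$ such that $\inf_{0\le t\le T}\sum_JZ_k(t)\ge1$ with probability close to one, for all late approximations. With high probability, on every sufficiently short time interval one of these gaps stays positive, and its local time is constant there. Together with tightness of the differences, this gives tightness of each $L_k$.

The defining properties of stationary solutions and (R) pass to subsequential limits. Fatou's lemma gives finite rates. ∎

**Proposition 7.** For rigid $v$, the solution of Lemma 6 with marginal $\pi_{a(v),v}$ satisfies $\ell_v(Z(t))=\ell_v(Z(0))$ a.s. for each $t$. Every mixture described in Theorems 1 and 2 is a stationary gap distribution.

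*Proof.* By (R), the increment over $[0,t]$ of
$$\frac1n\sum_{k=n+1}^{2n}\sum_{|i|\le k}Z_i=\frac1n\sum_{k=n+1}^{2n}(Y_{k+1}-Y_{-k})$$
has second moment at most $2t/n$. It also converges a.s. to $\ell_v(Z(t))-\ell_v(Z(0))$. This proves conservation.

The event $\{|\ell_v-s|<\varepsilon\}$ is thus invariant, and it is a function of $Z(T)$ for every $T$. Conditioning on it gives a stationary solution that still satisfies (R). Let $\varepsilon\downarrow0$. The compactness argument of Lemma 6 applies, since $\sum z_k=\infty$ under $\nu_{v,s}$. We obtain a stationary solution with marginal $\nu_{v,s}$ and property (R).

Under each product measure in the theorems, $z_k\ge c\,e_k/(1+|k|)$ with i.i.d. standard exponentials $e_k$. Hence $|Y_k(0)|\ge c'\log|k|$ for large $|k|$, a.s. By Lemma 5 the same holds under $\nu_{v,s}$. By (R) and Borel–Cantelli,
$$\sup_{0\le t\le T}|Y_k(t)-Y_k(0)|=O\big(\sqrt{\log|k|}\big).$$
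So all these solutions are tempered.

Finally, start a particle system from a mixture, using Proposition 4. Conditionally on the mixing parameter, uniqueness in law shows that its gap marginal is constant in time. ∎

## 4. Discrepancies

In Sections 4 and 5, all processes are adapted and belong to a stationary system with common noise $B$.

A *quasi-solution* $(Z,L)$ satisfies the requirements of a stationary solution for all large positive $k$, except that (2) has an additional term $dR_k$. The $R_k$ are continuous, have finite variation, and satisfy $\sum_kr(|R_k|)<\infty$. Sums $\sum_{k<n}$ start at a fixed, sufficiently large index.

For two solutions or quasi-solutions $(Z,L)$ and $(Z',L')$, put
$$\xi_k=(Z_k-Z_k')^+,\quad\eta_k=(Z_k'-Z_k)^+,\quad dQ_k=(dL_k'-dL_k)^+,\quad dP_k=(dL_k-dL_k')^+.$$
Let $q_k=r(Q_k)$ and $p_k=r(P_k)$. The processes $\xi_k,\eta_k$ are continuous with finite variation, and
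$$dQ_k=0\text{ on }\{\eta_k>0\},\qquad dP_k=0\text{ on }\{\xi_k>0\}.\tag{3}$$
Define $A_k$ and $\tilde A_k$ by
$$d\xi_k=\tfrac12\Delta\, dQ_k-dA_k,\qquad d\eta_k=\tfrac12\Delta\, dP_k-d\tilde A_k.\tag{4}$$

**Lemma 8.** Suppose the rates $r(L_k')$ are finite.

(a) At an index where both processes solve (2) exactly, $A_k=\tilde A_k$ is nondecreasing and $r(A_k)=\frac12\Delta q_k$. In particular, $q$ is convex there.

(b) For quasi-solutions with $r(L_k')=O(k)$, we have $\sum_k\big(r(|A_k|)+r(|\tilde A_k|)\big)<\infty$, and the limit
$$j(Z,Z')=\lim_{k\to\infty}\tfrac12(q_k-q_{k-1})\in[0,\infty)$$
exists. Moreover, $(Z\vee Z',L'-Q)$ and $(Z\wedge Z',L'+P)$ are quasi-solutions.

*Proof.* Subtracting the equations gives $\tilde A_k-A_k=R_k-R_k'$. By (3), we can choose a set of times $\mathcal H$ such that $dQ_k$ is carried by $\mathcal H$, $dP_k$ is carried by its complement, and
$$\{\xi_k>0\}\subset\mathcal H\subset\{\eta_k=0\}.$$
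The differential of a continuous finite-variation function vanishes on its zero set. Off $\mathcal H$, (4) therefore gives $dA_k=\frac12(dQ_{k-1}+dQ_{k+1})\ge0$. On $\mathcal H$, it gives $d\tilde A_k\ge0$ in the same way. Hence
$$dA_k\ge-d|R_k-R_k'|.$$
Applying (F3) to $\xi_k$ gives $r(A_k)=\frac12\Delta q_k$. This proves (a).

In (b), the negative parts of $\Delta q_k$ are summable, so $q_k-q_{k-1}$ converges in $(-\infty,\infty]$. Since $0\le q_k\le r(L_k')=O(k)$, the limit is finite and nonnegative. Summability follows from $r(|A_k|)\le\frac12\Delta q_k+2r(|R_k-R_k'|)$.

Finally, $Z\vee Z'=Z'+\xi$ and $Z\wedge Z'=Z'-\eta$. The measures $dL_k'-dQ_k=dL_k\wedge dL_k'$ and $dL_k'+dP_k=dL_k\vee dL_k'$ are carried by the respective zero sets. Now use (4). ∎

The number $j(Z,Z')$ is the rate at which positive discrepancy arrives from $+\infty$. The next lemma says that the mean gap is asymptotically at least the reciprocal of the pressure $r(L_k)$.

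**Lemma 9 (pressure inequality).** Let $(Z,L)$ be a quasi-solution with $r(L_k)\le\Lambda_k$ for large $k$, where $\Lambda_k\asymp k$ and $\Lambda_{k+1}-\Lambda_k=O(1)$. Then, for some constant $C$,
$$E\min\Big(\sum_{k<n}Z_k(0),\,C\log n\Big)\ge\sum_{k<n}\frac1{\Lambda_k}-O(1).$$

*Proof.* Take the block of $N=2b+1$ gaps with indices in $[b^2,(b+1)^2)$, for large $b$. Let $x_0\le\dots\le x_N$ be points with these gaps. Put $S=x_N-x_0$, $\Lambda=\Lambda_{b^2}$ and $h=b^{-3/2}$.

Apply Itô's formula to the bounded stationary process
$$F=\sum_{i<l}f(x_l-x_i),\qquad f(x)=\frac{(h-x)_+^3}{3h^2}.$$
On $[0,\infty)$ we have $-1=f'(0)\le f'\le0$. A collision inside the block contributes exactly $-dL_k$ to $dF$, because the terms involving any third particle cancel. The two local times just outside the block decrease distances, so their contribution is nonnegative. The drifts and the $R_k$ contribute $O(N^2)$ in expectation per unit time. Therefore
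$$E\sum_{i<l}f''(x_l-x_i)\le N\Lambda+O(N^2).$$
On the other hand, by Cauchy–Schwarz,
$$\sum_{i<l}f''(x_l-x_i)=\frac1{h^2}\int\Big(\sum_i\mathbf 1_{[x_i,x_i+h]}\Big)^2dx-\frac{N+1}h\ \ge\ \frac{N^2}{S+h}-\frac{N+1}h.$$
Thus $E[N^2/(S+h)]\le N\Lambda(1+O(b^{-1/2}))$. The arithmetic–geometric mean inequality gives
$$\min\Big(S,\frac{2N}\Lambda\Big)\ge\frac{2N}\Lambda-\frac{N^2}{\Lambda^2(S+h)}-h.$$
The expectation of the right side is at least $N/\Lambda-O(b^{-3/2})$. Also $N/\Lambda=\sum_{\rm block}1/\Lambda_k+O(b^{-2})$. Sum over the complete blocks below $n$, noting that the caps $2N/\Lambda$ add up to $O(\log n)$. ∎

In the setting of Lemma 8(b), fix a large $m$ and define, for $t\ge0$ and $k\geq m$,
$$J_k^+=\tfrac12(Q_k-Q_{k-1}),\qquad J_k^-=\tfrac12(P_k-P_{k-1}),\qquad D=\sum_{l\ge m}(|A_l|+|\tilde A_l|),$$
$$U_k=J_m^++D+\sum_{m\le l<k}\xi_l,\qquad V_k=J_m^--D+\sum_{m\le l<k}\eta_l.$$
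Let $\Xi_n=U_n(0)$ and $H_n=V_n(0)$. These are the initial positive and negative discrepancies in $[m,n)$.

**Lemma 10 (no overtaking).** Almost surely on $\{\Xi_\infty=\infty\}$, for all $n>m$ and $t>0$,
$$\max_{0\le s\le t}U_m(s)<\Xi_n\quad\Longrightarrow\quad V_m(t)\le H_n.$$

*Proof.* By (4), $dU_k\ge dJ_k^+$ and $dV_k\le dJ_k^-$. Together with (3), this gives
$$dU_{k+1}\ge0\text{ on }\{\eta_k>0\},\qquad dV_k\le0\text{ on }\{\xi_k>0\}.\tag{5}$$
Since $U_k$ is nondecreasing in $k$, for $s\le t$ we have
$$U_{2N}(s)\ge\frac1N\sum_{k=N+1}^{2N}U_k(s)\ge\Xi_N-\frac{Q_N(t)}{2N}.$$
Fatou's lemma gives $\liminf_N Q_N(t)/N<\infty$ a.s. Hence $\min_{s\le t}U_k(s)\to\infty$ as $k\to\infty$.

The rest is pathwise. Choose a nonincreasing $C^1$ function $f$ that equals $1$ up to $\max_{s\le t}U_m(s)$ and equals $0$ from $\Xi_n$ on. Put $\Phi=\sum_{k\ge m}\eta_kf(U_{k+1})$, which is a finite sum on $[0,t]$. Using $\eta_k=V_{k+1}-V_k$ and summing by parts,
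$$d\Phi=\sum_{k\ge m}\eta_kf'(U_{k+1})\,dU_{k+1}+\sum_{k\ge m}\big(f(U_k)-f(U_{k+1})\big)\,dV_k-f(U_m)\,dV_m.$$
The factor $f(U_k)-f(U_{k+1})$ is nonnegative and vanishes unless $\xi_k>0$. So both sums are nonpositive by (5). Since $f(U_m)=1$, we get $V_m(t)\le\Phi(0)-\Phi(t)\le H_n$. ∎

## 5. Inflow from infinity forces a larger speed

Put $v_+=\liminf_{k\to\infty}G_k/k\le\gamma$. For $u<v_+$, a *reference of speed $u$* is an ergodic stationary solution $Z'$, on an interval unbounded to the right, such that
$$\lambda_k':=r(L_k')=2(G_k-uk)+\text{const},\qquad\sup_nE\Big|\sum_{k<n}\big(Z_k'(0)-1/\lambda_k'\big)\Big|<\infty.\tag{6}$$
Note that $\lambda_k'\asymp k$.

Consider a solution from Lemma 6 with $v=u$. By (R), (1) and the ergodic theorem, almost every ergodic component satisfies the first relation in (6). The constant may depend on the component.

If $u<v_+$ and the interval is unbounded to the right, then $\sup_n|\sum_{k<n}(Z_k'(0)-1/\lambda_k^{a,u})|$ is in $L^2$ by Doob's inequality. Changing the constant changes $\sum_{k<n}1/\lambda_k$ by $O(1)$. So almost every component is a reference. In particular, references exist for every $u<v_+$. By (F2), a reference can be adjoined to any ergodic system so that the joint system is ergodic.

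**Proposition 11.** Let $Z$ be a quasi-solution and $Z'$ a reference of speed $u$, jointly ergodic. Suppose $j=j(Z,Z')>0$.

(a) If $r(L_k)<\infty$ for large $k$, then $p_k=o(k)$.

(b) Without that assumption, $E\sum_{k<n}\eta_k(0)=o(\log n)$.

(c) If $Z$ is a stationary solution on $\mathbb K$, then $P\big(Y_1(t)-Y_1(0)>(u+j/2)t\big)\to1$ as $t\to\infty$.

*Proof.* By the ergodic theorem, $U_m(t)/t$ converges a.s. to a constant $j_m$. By Lemma 8, $j_m\to j$ and $r(D)\to0$ as $m\to\infty$. Changing $m$ changes $\Xi_n$ and $H_n$ only by finitely many terms.

**(a)** By (F3), $\frac12\Delta p_k=r(\tilde A_k)$, which is summable. So $\frac12(p_k-p_{k-1})$ has a limit $j^-\in[0,\infty)$. We must show $j^-=0$. Put
$$\tau_n=\sum_{k<n}2k/(\lambda_k')^2\asymp\log n.$$

Apply Lemma 9 to $Z\wedge Z'=Z'-\eta$ with $\Lambda_k=\lambda_k'+2(j^-+\varepsilon)k$. Use (6) and $1/\lambda-1/(\lambda+x)\le x/\lambda^2$. Since $\varepsilon>0$ is arbitrary,
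$$EH_n\le j^-\tau_n+o(\log n).\tag{7}$$

Next apply Lemma 9 to $Z\vee Z'=Z'+\xi$ with $\Lambda_k=\lambda_k'-x_k$, where $x_k=2(1-\varepsilon)jk$. This is allowed because $\lambda_k'\ge q_k\sim2jk$. We have
$$\frac1{\lambda_k'-x_k}-\frac1{\lambda_k'}\ge\frac{x_k}{(\lambda_k')^2}\Big(1+\frac{x_k}{\lambda_k'}\Big),$$
and $x_k/\lambda_k'$ is bounded away from zero uniformly in $\varepsilon\le1/2$. Fixing a small $\varepsilon$, we obtain constants $C,\delta>0$ with
$$E\min(\Xi_n,C\log n)\ge(1+\delta)j\tau_n-O(1).\tag{8}$$

Suppose $j^->0$. Then $V_m(t)/t\to j_m^-$ a.s., where $j_m^-\to j^-$ as $m\to\infty$. On $\{\Xi_\infty=\infty\}$, apply Lemma 10 with $t=(1-\varepsilon')\Xi_n/j_m$. Let $n\to\infty$, then $\varepsilon'\downarrow0$ and $m\to\infty$. This gives $\liminf_n H_n/\Xi_n\ge j^-/j$. Consequently
$$\limsup_{n\to\infty}\frac{\min(\Xi_n,C\log n)-(j/j^-)H_n}{\log n}\le0\quad\text{a.s.},$$
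the inequality being trivial on $\{\Xi_\infty<\infty\}$.

These ratios are at most $C$. By the reverse Fatou lemma, their expectations have nonpositive limsup. This contradicts (7) and (8). So $j^-=0$. By (7), this also proves (b) when the rates are finite.

**(b)** Adjoin a reference $Z''$ of speed $u''<-\gamma$, and put $\bar Z=Z\vee Z''$. It is a quasi-solution with $d\bar L_k=dL_k\wedge dL_k''$. So its rates are finite, and $j(\bar Z,Z')\ge j>0$. Since $\eta_k\le(Z_k'-\bar Z_k)^++Z_k''$, the finite-rate case and (6) give
$$\limsup_{n\to\infty}\frac{EH_n}{\log n}\le\frac1{2(|u''|-\gamma)}.$$
Let $u''\to-\infty$.

**(c)** We first show that $P(\Xi_n\ge c\log n)\to1$ for some $c>0$.

Since $\lambda_k'\ge q_k\sim2jk$, we have $u+j\le v_+$. Adjoin a reference $Z^1$ of speed $u+j/2$. Its rates are $\lambda_k^1=\lambda_k'-jk+O(1)$, so $j(Z^1,Z')\ge j/2$. By (a) applied to $(Z^1,Z')$, the measure $(dL_k'-dL_k^1)^+$ has rate $jk+o(k)$. The inequality
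$$(dL_k'-dL_k)^+\le(dL_k'-dL_k^1)^++(dL_k^1-dL_k)^+$$
then gives $j(Z,Z^1)\ge j/2$. At time zero,
$$\Xi_n\ge\sum_{m\le k<n}(Z_k^1-Z_k')-\sum_{m\le k<n}(Z_k^1-Z_k)^+.$$
By (6), the first sum is at least $2c\log n$ with probability tending to one, for some $c>0$. By (b) applied to $(Z,Z^1)$, the second sum is $o(\log n)$ in probability. This proves the claim. In particular, $\Xi_\infty=\infty$ a.s.

Take $n=\lceil e^{Kt}\rceil$ with $cK>j_m+1$. Lemma 10 and (b) give $V_m(t)^+/t\to0$ in probability. By (1),
$$Y_m(t)-Y_m(0)=Y_m'(t)-Y_m'(0)+U_m(t)-V_m(t)-2D(t),$$
and $Y_m'(t)/t\to u$. Choose $m$ so large that $j_m-2r(D)>3j/4$. Since $Y_m(t)-Y_1(t)$ is stationary, (c) follows. ∎

Reflection, that is $Y_k\mapsto-Y_{-k}$ and $g_k\mapsto-g_{-k}$, gives the corresponding statements at $-\infty$.

## 6. Identification of the ergodic solutions

**Lemma 12.** Join a stationary solution $Z$ on $\mathbb K$ with a stationary solution $Z'$ on $I\subset\mathbb K$. Assume that $Z'$ has finite rates, that $\lambda_e\le0$ at its endpoints, and that $q$ is bounded.

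(a) If $I\ne\mathbb Z$, then $Q=0$ and $Z\le Z'$ on $I$.

(b) If $I=\mathbb Z$ and $Z'$ is tempered, then a.s. either $Z\le Z'$ at all times or $Z\ge Z'$ at all times.

*Proof.* The sequence $q$ is bounded, nonnegative and convex, and it vanishes at the endpoints. So it is constant, and it is zero in case (a). By Lemma 8, $A=\tilde A=0$.

If $\xi_i(0)>0$ and $Q_i(1)=0$, then (4) gives $Z_i>0$ on $[0,1]$, so $L_i(1)=0$. By (F4),
$$P(Q_i(1)>0\mid\mathcal F_0)>0\quad\text{on }\{\xi_i(0)>0\}.\tag{9}$$
This proves (a).

For (b), we first show that discrepancies of opposite signs never coexist. Otherwise, choose $i,l$ with $|i-l|$ minimal such that $P(\xi_i(0)>0,\eta_l(0)>0)>0$. Assume $i<l$, the other case being symmetric. By stationarity and continuity, opposite signs never occur at a smaller distance.

By (9), with positive probability this event occurs and $\tau=\inf\{t\geq0:Q_i(t)+P_l(t)>0\}$ is finite. Neither $\xi_i$ nor $\eta_l$ decreases before $\tau$, so both are positive on some interval $[\tau,\tau+\delta]$. On that interval, minimality gives $\xi_k=\eta_k=0$ for $i<k<l$.

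By (4), the increments of $Q_k$ over the interval are affine in $k\in[i,l+1]$. They are nonnegative, and they vanish at $k=l$ by (3). So they all vanish. Likewise the increments of $P_k$ vanish for $k\in[i-1,l]$. This contradicts the definition of $\tau$.

Next we show that the sequence $\xi$ cannot die out. Suppose $\xi(s)\ne0$, and let $\tau>s$ be the first later time with $\xi(\tau)=0$. Some $Z_k'(\tau)$ is positive, so $Q_k$ is constant on some $[\tau-\delta,\tau]$. On this interval $d\xi_k=\frac12(dQ_{k-1}+dQ_{k+1})\ge0$, and $\xi_k(\tau)=0$. Hence $\xi_k=0$ and $Q_{k\pm1}$ are constant there. By induction $\xi=0$ on the whole interval, a contradiction.

Thus $\mathbf 1\{\xi(t)\ne0\}$ is nondecreasing and stationary, hence a.s. constant in $t$. This proves (b). ∎

**Proposition 13.** The marginal $\mu$ of an ergodic stationary solution $Z$ on $\mathbb Z$ belongs to $\mathcal E$.

*Proof.* **Step 1: choice of speed.** Let $w\in[-\infty,\infty]$ be a subsequential limit, as $t\to\infty$, of medians of $(Y_1(t)-Y_1(0))/t$. Let $u$ be the point of $[-\gamma,\gamma]$ nearest to $w$.

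For $a>0$, let $I_a$ be the largest interval containing $0$ on which $\lambda^{a,u}$ is positive. Let $Z^a$ be the solution on $I_a$ given by Lemma 6. Join it with $Z$ and consider a typical ergodic component, in which $Z$ keeps its law.

Suppose $q$ is unbounded to the right. By convexity, $j>0$. Since $q_k\le2(G_k-uk)+O(1)$, we have $u<v_+\le\gamma$, and the component of $Z^a$ is a reference. Proposition 11(c) gives $w>u$. This contradicts the choice of $u$. By reflection, $q$ is also bounded to the left. Lemma 12 now yields:

- If $(a,u)\notin\Sigma$, then $Z\le Z^a$ on $I_a$ a.s.
- If $(a,u)\in\Sigma$, then a.s. $Z\le Z^a$ at all times or $Z\ge Z^a$ at all times.

We will use two observations. First, $Z_0\le Z_0^a$ cannot hold a.s. for arbitrarily large $a$, because $Z_0^a\sim\operatorname{Exp}(a)$ and $Z_0\not\equiv0$. In particular, $a_0=\inf\{a:(a,u)\in\Sigma\}$ is finite. Second, if $a^*\ge a_0$ and $Z\ge Z^a$ a.s. for every $a>a^*$, then $(a^*,u)\in\Sigma$. Otherwise some $\lambda_k^{a,u}$ would tend to $0$ as $a\downarrow a^*$, and $Z_k$ would be infinite.

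**Step 2: $u$ is soft.** Call $a>a_0$ *high* if $P(Z\ge Z^a\text{ always})>0$, and *low* if $P(Z\le Z^a\text{ always})>0$. We claim that a high $a$ cannot be smaller than a low $a'$.

Let $S_n(z)=\sum_{|k|\le n}z_k$ and $\sigma_n^2=\sum_{|k|\le n}(\lambda_k^{a,u})^{-2}$, so that $\sigma_n\to\infty$. Since $\lambda_k^{a,u}\ge a-a_0$, the sequences $\lambda^{a,u}$ and $\lambda^{a',u}$ are comparable. So the means of $S_n$ under $\pi_{a,u}$ and $\pi_{a',u}$ differ by at least $c\sigma_n^2$, and both variances are at most $\sigma_n^2$. If $c_n$ is the midpoint of the means, then
$$\pi_{a,u}(S_n\le c_n)\to0,\qquad\pi_{a',u}(S_n\ge c_n)\to0.$$
By (F2), the invariant event $F=\{Z\ge Z^a\text{ always}\}$ is independent of $Z$. Hence
$$\mu(S_n\le c_n)\le\pi_{a,u}(S_n\le c_n)/P(F)\to0.$$
Similarly $\mu(S_n\ge c_n)\to0$. This contradiction proves the claim.

Let $a^*$ be the infimum of the high values. It is finite by the first observation. By the claim, $Z\ge Z^a$ a.s. for every $a>a^*$, so $(a^*,u)\in\Sigma$. For $0<a<a^*$ with $a\ne a_0$, we have $Z\le Z^a$ on $I_a$ a.s. Moreover $I_a\uparrow\mathbb Z$ as $a\uparrow a^*$.

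Letting $a\to a^*$ from both sides, we see that each finite-dimensional marginal of $\mu$ both dominates and is dominated by that of $\pi_{a^*,u}$. Thus $\mu=\pi_{a^*,u}$.

**Step 3: $u$ is rigid.** Put $Z'=Z^{a(u)}$ and $\ell=\ell_u$. Since $Z$ and $Z'$ are ordered,
$$\ell(Z(t))=\ell(Z'(t))+\sum_k\big(Z_k(t)-Z_k'(t)\big)\in[-\infty,\infty]\tag{10}$$
exists a.s. for each $t$.

Let $J$ be a bounded open real interval. The event $\{\ell(Z')\in J\}$ has positive probability by the proof of Lemma 5. It is invariant by Proposition 7, and so independent of $Z$. On this event, $\ell(Z(0))$ and $\ell(Z(t))$ cannot lie on opposite sides of $J$, because the order of $Z$ and $Z'$ is constant in time. By independence, they a.s. do not lie on opposite sides of $J$.

Taking all $J$ with rational ends gives $\ell(Z(t))=\ell(Z(0))$ a.s. By ergodicity this value is a constant $s$.

The functional $\ell$ is finite under every $\pi_{a,u}$, since $\sum_k|1/\lambda_k^{a,u}-1/\lambda_k^{a(u),u}|<\infty$. If $s=-\infty$, then $Z\le Z^a$ for all $a>a_0$, contrary to the first observation. If $s=+\infty$, then $Z\ge Z^a$ for all $a>a_0$, so $(a_0,u)\in\Sigma$. This is false, because rigidity forces $\min_k\lambda_k^{a_0,u}=0$. Hence $s$ is finite.

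Now condition on $\{|\ell(Z')-s|<\varepsilon\}$. The law of $Z(0)$ is still $\mu$. By (10) and the ordering, $\sum_k|Z_k(0)-Z_k'(0)|<\varepsilon$. Letting $\varepsilon\downarrow0$ gives $\mu=\nu_{u,s}$. ∎

**Proposition 14.** The marginal of an ergodic stationary solution $Z$ on $\mathbb K=\mathbb N$ is one of the product measures in Theorem 2.

*Proof.* By the ergodic theorem, $Y_1(t)/t\to v=g_1-\frac12r(L_1)\in[-\infty,\infty)$.

Let $u\ge v$ be such that $\lambda^{0,u}$ is positive on $\mathbb N$. Join $Z$ with the corresponding solution $Z'$ from Lemma 6. As in Step 1 above, Proposition 11(c) forces $j=0$ in almost every ergodic component. So $q$ is bounded there, and Lemma 12(a) gives $Q=0$ and $Z\le Z'$.

If $v=-\infty$, letting $u\to-\infty$ gives $Z_1\equiv0$, which is impossible. So $r(L_1)$ is finite. By (2), (F3) and induction, $r(L_k)=\lambda_k^{0,v}$ for all $k\ge1$. These rates are positive by (F4).

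We may therefore take $u=v$. By (R) and $L_0'=0$, the processes $L_k'$ have the same rates as the $L_k$. Since $Q=0$, this forces $L=L'$, so $Z'-Z$ is constant in time. On $\{Z_k'(0)>Z_k(0)\}$ we would have $L_k'\equiv0$, so this event is null by (F4). Hence $Z=Z'$. ∎

## 7. Proofs of the main results

*Proof of Theorems 1 and 2.* The listed mixtures are stationary by Proposition 7. Conversely, a stationary gap distribution is the marginal of a stationary solution. By (F1) and Propositions 13 and 14, it is a mixture of the listed measures.

It remains to prove uniqueness of the mixing measure. In the one-sided case, $x\mapsto\mu(z_1>x)$ is the Laplace transform of the law of $2(g_1-v)$, so it determines that law.

In the two-sided case, define
$$\hat v(z)=\sup\Big\{u\in\mathbb Q:\ \liminf_{n\to\infty}\frac1n\sum_{k=1}^n\lambda_k^{0,u}z_k>1\Big\}.$$
Under $\pi_{a,v}$ we have $\frac1n\sum_{k=1}^n\lambda_k^{a,v}z_k\to1$ a.s. Since $\lambda_k^{a,v}=O(k)$, the ratio $\lambda_k^{0,u}/\lambda_k^{a,v}$ is eventually at least $1+c$ if $u<v$, and at most $1-c$ if $u>v$, for some $c>0$. Thus $\hat v=v$ a.s. under $\pi_{a,v}$. By Lemma 5, the same holds under $\nu_{v,s}$.

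So a mixture determines the law of $v$ and the conditional mixtures given $v$. For rigid $v$, the remaining parameter is $s=\ell_v(z)$. For soft $v$, the conditional tail of $z_0$ is the Laplace transform of the conditional law of $a$. ∎

*Proof of Corollary 3.* If there is no rigid $v$, apply Theorem 1. If $v$ is rigid, the event $\{\hat v=v,\ \ell_v=s\}$ has full $\nu_{v,s}$-measure. It is null under every $\pi_{a,v'}$: either $v'\ne v$, or $\ell_v$ has an independent exponential summand and hence no atoms. So $\nu_{v,s}$ is not a mixture of the product measures $\pi_{a,v'}$.

If $\sum(g_k-g_\infty)^2<\infty$, then $\lambda_k^{a,v}=2(g_\infty-v)k+O(1+\sqrt{|k|})$. Positivity forces $v=g_\infty$, and then $\sum(\lambda_k^{a,v})^{-2}=\infty$.

For constant tails, $\lambda_k^{a,v}=2(g_\pm-v)k+O(1)$ as $k\to\pm\infty$. The rigid values are therefore exactly those with $g_-<v<g_+$. ∎
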